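\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Expl}[Thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gam}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\es}{\emptyset}
\newcommand{\sub}{\subset}
\newcommand{\sig}{\sigma}
\newcommand{\E}[1]{{\rm E}(#1)}
\newcommand{\uE}{\underline{\rm E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\asrk}{asrk}
\DeclareMathOperator{\conedim}{conedim}

\title{Asymptotic cones and finite cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

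\begin{document}

\maketitle

\begin{abstract}
Hyperbolic groups act properly on finite dimensional contractible complexes,
for instance on their injective hulls. We prove a cohomological counterpart in
every rank. If the asymptotic cones of a finitely generated group $\Gam$ are
contractible and of bounded dimension, then $\Gam$ has finite rational
cohomological dimension, its finite subgroups have bounded order, and its
torsion-free subgroups have finite cohomological dimension. Consequently a
combable group, in particular an automatic group, either has these properties
or has an asymptotic cone containing an isometric copy of Hilbert space. The
first alternative holds if the group has stable intervals. We also answer a
question left open by Lang: a group with stable intervals can have an infinite
dimensional injective hull.
\end{abstract}


\section{Introduction}

A finitely generated group $\Gam$ with word metric $d$ is called
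{\em combable} if there are a constant $C$ and paths
$\gamma_x \colon \{0,1,2,\dots\} \to \Gam$, one for each $x \in \Gam$, such
that $\gamma_x(0) = 1$, $\gamma_x(t) = x$ for $t \ge C\,d(1,x)$, and
\begin{equation} \label{eq:comb}
d(\gamma_x(s),\gamma_y(t)) \le C\bigl(d(x,y) + |s-t|\bigr).
\end{equation}
This weak form of non-positive curvature is invariant under quasi-isometries.
It holds for automatic groups and for groups acting properly and coboundedly
on CAT(0) spaces or on injective metric spaces. A combable group is of type
$F_\infty$, that is, it has a classifying space with finitely many cells in
each dimension~\cite{Alo,Eps}. More generally, Riley~\cite{Ril} proved this for
all groups with contractible asymptotic cones.

These arguments lose a constant factor in each dimension, and they do not
bound the dimension itself. It is an old question whether a torsion-free
automatic group must have finite cohomological dimension. For hyperbolic
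groups a bound comes from the Rips complex (see~\cite{MeiS}), or from the
injective hull $\E{\Gam}$, which by a theorem of
Lang~\cite[Theorem~1.4]{Lan} is a cocompact model for the classifying space
$\uE\Gam$ for proper actions. The first method extends to asymptotically
CAT(0) groups~\cite{Zar} and the second to Helly groups~\cite{CCG}. Both
extensions rest on sharp metric conditions that a quasi-isometry destroys. The
results of Gersten~\cite{Ger}, Sauer~\cite{Sau} and Margolis~\cite{Mar} do
express the cohomological dimension in coarse terms, but only for groups for
which it is already known to be finite.

The same difficulty is visible in~\cite{Lan}. There $\E{\Gam}$ is shown to be a
locally finite model for $\uE\Gam$ whenever $\Gam$ has stable intervals, and
the question whether it is finite dimensional is left open beyond the
hyperbolic case.

The purpose of this paper is to show that finite dimensionality can be read
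off from the topology of the asymptotic cones. An {\em asymptotic cone} of
$\Gam$ is an ultralimit of the pointed spaces $(\Gam,d/R_i,1)$, for some
sequence $R_i \to \infty$ and some non-principal ultrafilter. We write
$\conedim(\Gam)$ for the supremum of the covering dimensions of all
{\em finite dimensional compact} subsets of asymptotic cones of $\Gam$. Thus
$\conedim(\Gam) \le n$ if all cones have dimension at most $n$. The cones of a
hyperbolic group are $\R$-trees, so they are contractible and
$\conedim(\Gam) \le 1$. Cohomological dimension over $\Z$ and $\Q$ is denoted
by $\cd$ and $\cd_\Q$.

\begin{Thm} \label{Thm:main}
Let $\Gam$ be a finitely generated group whose asymptotic cones are all
contractible, and suppose that $\conedim(\Gam) < \infty$. Then there is an
integer $k_0$ such that $H^k(\Gam;M) = 0$ for all $k > k_0$ and all
$\Gam$-modules $M$ that satisfy $H^j(\Lambda;M) = 0$ for every finite subgroup
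$\Lambda$ and every $j \ge 1$. In particular:
\begin{enumerate}
\item[\rm (1)] $\cd_\Q(\Gam) \le k_0$;
\item[\rm (2)] every torsion-free subgroup $\Gam'$ satisfies
$\cd(\Gam') \le k_0$;
\item[\rm (3)] there is a bound on the orders of the finite subgroups of $\Gam$.
\end{enumerate}
\end{Thm}

By standard results (see~\cite{Bro,Lue}), such a group has a finitely dominated
$K(\Gam,1)$ if it is torsion-free, and a finite dimensional model for
$\uE\Gam$ if it is virtually torsion-free.

There is a converse. Recall that the {\em asymptotic rank} $\asrk(\Gam)$ is the
supremum of all $n$ such that some asymptotic cone contains an isometric copy
of the unit ball of an $n$-dimensional normed space. It is equivalent to ask
for a bi-Lipschitz copy of a compact subset of $\R^n$ of positive
measure~\cite[Proposition~3.1]{Wen}.

\begin{Prop} \label{Prop:converse}
If all asymptotic cones of $\Gam$ are contractible, then
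$\conedim(\Gam) \le \cd(\Gam)$ and $\asrk(\Gam) \le \cd_\Q(\Gam)$.
\end{Prop}

Hence a torsion-free group with contractible cones has finite cohomological
dimension if and only if $\conedim(\Gam) < \infty$. For combable groups the
criterion takes the following form.

\begin{Thm} \label{Thm:comb}
For a combable group $\Gam$, the following are equivalent:
\begin{enumerate}
\item[\rm (1)] $\cd_\Q(\Gam) < \infty$;
\item[\rm (2)] $\asrk(\Gam) < \infty$;
\item[\rm (3)] no asymptotic cone of $\Gam$ contains an isometric copy of the
Hilbert space $l_2$.
\end{enumerate}
If these conditions hold, then so do all conclusions of
Theorem~\ref{Thm:main}.
\end{Thm}

This adds finite dimensionality to the features of hyperbolic groups that
persist in finite asymptotic rank; compare~\cite{Wen,KleL}. The combing need
not be geodesic or convex, and no control is assumed as its base point varies.
So the theorem applies to every group that is quasi-isometric to a CAT(0) group
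(where (2) holds by~\cite{Kle}), to a Helly group, or to any other combable
group of finite rational dimension. We do not decide whether every automatic
group has finite asymptotic rank.

We return to the setting of~\cite{Lan}. The {\em interval} $I(x,y)$ consists of
all $v$ with $d(x,v) + d(v,y) = d(x,y)$. The group has {\em $\beta$-stable
intervals} if $I(x,y)$ and $I(x,y')$ are at Hausdorff distance at most $\beta$
whenever $d(y,y') = 1$.

\begin{Thm} \label{Thm:stable}
A combable group with $\beta$-stable intervals satisfies all conclusions of
Theorem~\ref{Thm:main}. However, there is such a group whose injective hull is
infinite dimensional.
\end{Thm}

Whether combability can be omitted from the first statement is left open.

The proof of Theorem~\ref{Thm:main} compares the Rips complexes $P_R$ and
$P_{R/2}$. We show that, for $R \ge R_0$, a cohomology class of $\Gam$ that
vanishes on $P_{R/2}$ also vanishes on $P_R$, where $R_0$ {\em does not depend
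on the degree of the class}. A point of $P_R$ is a probability measure $\mu$
whose support may have exponentially many points in terms of $R$, far too many
to be controlled by a compact subset of a cone. We therefore replace $\mu$ by a
canonical ``core'', the set of points that are often close to a filling of a
random simplex with vertices drawn from $\mu$. The fillings are constructed in
Section~\ref{Sect:thin}. In Section~\ref{Sect:cores} we prove that cores are
non-empty and uniformly precompact after rescaling, and that their low
dimensional homology dies in larger cores. Section~\ref{Sect:descent} turns
this into the statement about cohomology classes. Stable intervals are treated
in Section~\ref{Sect:intervals}, and the proofs are completed in
Section~\ref{Sect:proofs}.


\section{Thin sets} \label{Sect:thin}

In Sections~\ref{Sect:thin}--\ref{Sect:descent}, $\Gam$ is a finitely generated
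group with contractible asymptotic cones, and $X = (\Gam,d)$.

For a metric space $A$, the {\em Rips complex} $P_t(A)$ has as simplices the
finite subsets of diameter at most $t$. We put $P_t := P_t(X)$ and allow
$t = \infty$. Unless stated otherwise, homology is reduced and integral. It is
computed from the augmented complex $C_*$ of ordered chains, generated by
tuples of vertices that span a simplex. Note that $\Gam$ acts freely on such
tuples. We use the acyclic carrier theorem, and the prism operator between
contiguous simplicial maps, without further comment. For dimension theory we
refer to~\cite{HurW}.

Let $N(A,t)$ be the largest cardinality of a subset of $A$ with mutual distances
greater than $t$. A {\em $t$-net} is an inclusion-maximal such subset. The
function $N(\cdot,t)$ is monotone and subadditive, and
\begin{equation} \label{eq:nbhd}
N(A',t) \le N(A,t/2) \quad \text{if $A'$ lies within distance $t/4$ of $A$.}
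\end{equation}
Let $a,R \ge 1$ and $0 \le \theta \le 1$. A non-empty set $A \sub X$ is
{\em $(a,\theta)$-thin at scale $R$} if
\[
\diam(A) \le aR \quad \text{and} \quad N(A,sR) \le (2/s)^a
\quad \text{for all $s \in (0,1]$ with $s \ge \theta$.}
\]
Since $2/s \ge 2$, any bound that is polynomial in $1/s$ can be put in this form
by increasing $a$. The hypotheses on the cones enter through the next lemma.

\begin{Lem} \label{Lem:compact}
For all $a \ge 1$ and $\eps \in (0,1]$ there is
$\delta = \delta(a,\eps) \in (0,\eps]$ such that the following hold whenever $A$
is $(a,\delta)$-thin at a scale $R \ge 1/\delta$.
\begin{enumerate}
\item[\rm (1)] There is a set $F$ of at most $1/\delta$ points, within distance
$R/\delta$ of $A$, such that the inclusion
$P_{\delta R}(A) \to P_{\eps R}(A \cup F)$ is null-homotopic.
\item[\rm (2)] If $n := \conedim(\Gam)$ is finite, then $A$ has a partition into
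classes of diameter at most $\eps R$ such that every simplex of
$P_{\delta R}(A)$ meets at most $n+1$ classes.
\end{enumerate}
\end{Lem}

\begin{proof}
Otherwise there are counterexamples $A_i$ at scales $R_i \to \infty$, with
$\delta_i \to 0$. We may assume that $1 \in A_i$. The limits of sequences
$x_i \in A_i$ form a closed subset $K$ of a corresponding cone $Y$, and
$N(K,s) \le (2/s)^a$ for $0 < s \le 1$. So $K$ is compact and has finite
Hausdorff dimension, hence finite covering dimension.

Let $0 < \eta \le \eps/10$, let $Z$ be an $\eta$-net of $K$, and represent each
$z \in Z$ by points $z_i \in A_i$. For almost all $i$, in the sense of the
ultrafilter, every $x \in A_i$ lies within $2\eta R_i$ of some $z_i$. Put
$p_i(x) := z$. For almost all $i$ we then have
\[
\bigl| d(p_i(x),p_i(y)) - d(x,y)/R_i \bigr| \le 5\eta \qquad (x,y \in A_i),
\]
and $p_i$ maps simplices of $P_{\delta_iR_i}(A_i)$ to sets of diameter at most
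$6\eta$.

A contraction of $K$ in $Y$ is uniformly continuous. So, if $\eta$ is small,
there are maps $h_0,\dots,h_m \colon Z \to Y$, with $h_0$ the inclusion and $h_m$
constant, such that $\diam(h_l(T) \cup h_{l+1}(T)) < \eps$ whenever
$\diam(T) \le 6\eta$. Represent the finitely many points $h_l(z)$ by sequences
in $X$, and let $F_i$ consist of their $i$-th terms. For almost all $i$ the
maps $h_l \circ p_i$ give a chain of contiguous maps
$P_{\delta_iR_i}(A_i) \to P_{\eps R_i}(A_i \cup F_i)$, the first of which is
contiguous to the inclusion. Thus (1) holds for almost all $i$.

If $\dim(K) \le n$, take a finite closed cover of $K$ of multiplicity at most
$n+1$ by sets of diameter at most $\eps/2$. If $\eta$ is small, no set of
diameter at most $6\eta$ meets more than $n+1$ members. Making the members
disjoint and pulling them back by $p_i$, we get (2) for almost all $i$. This is
a contradiction.
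\end{proof}

Next we fill all simplices of a given dimension by thin chains. The method of
repeated subdivision follows Riley~\cite{Ril}; we need to keep track of packing
numbers at all scales. For a tuple $\sig$, put
$D(\sig) := \max\{1,\diam(\sig)\}$.

\begin{Prop} \label{Prop:fill}
For every $k$ there are $r,a \ge 1$ and an equivariant chain map
$\phi \colon C_j(P_\infty) \to C_j(P_r)$, defined for $j \le k$ and equal to the
identity for $j \le 0$, with the following property. The set $V(\sig)$ of all
vertices of $\sig$ and of $\phi(\sig)$ is $(a,0)$-thin at scale $D(\sig)$.
\end{Prop}

\begin{proof}
Let $k \ge 1$, and suppose that $\phi$ and $r$ are given in degrees less than
$k$. Let $\sig$ be a $(k+1)$-tuple; all constants below are independent of
$\sig$. Put $D := D(\sig)$ and $D_j := 2^{-j}D$. The union $A$ of the sets
$V(\tau)$ over the facets $\tau$ of $\sig$ is $(a_1,0)$-thin at scale $D$, for
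some $a_1$, and $z := \phi(\partial\sig)$ is a cycle in $P_r(A)$.

We claim that there is a constant $c$ such that, if $D \ge c$, then
\begin{equation} \label{eq:w}
z = \partial(w_1 + \dots + w_l),
\end{equation}
where $D_l \ge 1$, the chain $w_j$ involves at most $2^{cj}$ tuples, each of
diameter at most $D_j$, the vertices of $w_1$ lie within $cD$ of $A$, and those
of $w_2,\dots,w_l$ lie in $A$. Indeed, let $l \ge 2$ be maximal with
$D_l \ge 2r$. For $1 \le j < l$ let $p_j$ be a nearest point map from $A$ to a
$(D_j/8)$-net of $A$, and let $p_l$ be the identity. The cardinality of $p_j(A)$
is at most exponential in $j$. For $j \ge 2$, the prism operator gives $w_j$
with $\partial w_j = p_jz - p_{j-1}z$, and its tuples have diameter at most
$r + D_{j-1}/4 \le D_j$. If $D$ is large, Lemma~\ref{Lem:compact}(1) shows that
$z$ bounds in $P_{D/4}(A \cup F)$ for a set $F$ of bounded cardinality within
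$cD$ of $A$. We obtain $w_1$ by applying $p_1$, extended by the identity, to
such a filling. This proves the claim.

Now define $\phi(\sig)$ by induction on $\diam(\sig)$, making choices for one
tuple in each orbit. If $D < c$, let $\phi(\sig)$ be a cone over $z$ with apex in
$A$. If $D \ge c$, put
\[
\phi(\sig) := \phi(w_1 + \dots + w_l) + u, \qquad
\text{where } \partial u = z - \phi(z).
\]
Then $\partial\phi(\sig) = z$. Since $z$ lies in $P_r$, the acyclic carrier
theorem lets us choose $u$ in $P_{r'}$ and within distance $r'$ of $A$, for some
constant $r'$. So $\phi$ takes values in a fixed Rips complex.

Put $\varrho := 2(a_1 + c + r')$. By induction, $V(\sig)$ lies within $\varrho D$
of each vertex of $\sig$. It remains to show that, for a suitable exponent $e$,
\begin{equation} \label{eq:pack}
N(V(\sig),t) \le \max\{1,\,4\varrho D/t\}^e \qquad (t > 0).
\end{equation}
This is clear for $t \ge 2\varrho D$, so let $\lambda := 4\varrho D/t > 2$. If
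$\tau$ occurs in $w_j$ and $4\varrho D_j < t$, then $j \ge 2$ and $V(\tau)$ lies
within $t/4$ of $A$. These sets and the $r'$-neighborhood of $A$ together
contribute at most $c'\lambda^{a_1}$ to $N(V(\sig),t)$, for some constant $c'$.
This follows from~\eqref{eq:nbhd} and, when $t < 4r'$, from
$|A| \le (4D)^{a_1}$. By induction, the other sets $V(\tau)$ contribute at most
$\sum_{j \ge 1} 2^{cj}(2^{-j}\lambda)^e$. If $e$ is large, each of the two
contributions is at most $\lambda^e/2$. This gives~\eqref{eq:pack}, also in the
initial case $D < c$, where $V(\sig) \sub A$.
\end{proof}

In the next result it is essential that $b$ is independent of $\theta$.

\begin{Prop} \label{Prop:hull}
For all $a$ and $k$ there is $b \ge a$ with the following property. If
$\theta R \ge 1$, then every set $A$ that is $(a,\theta)$-thin at scale $R$ lies
in a set $A'$, $(b,\theta)$-thin at scale $R$, such that
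$P_t(A) \to P_{bt}(A')$ is zero on homology in degrees at most $k$ for all
$t \ge \theta R$.
\end{Prop}

\begin{proof}
Take $\phi$ and $r$ from Proposition~\ref{Prop:fill}, up to degree $k+1$. Put
$R_j := 2^{-j}R$, and let $l$ be maximal with $R_l \ge \theta R$. Choose
$R_j$-nets $A_0 \sub \dots \sub A_l$ of $A$ and nearest point maps
$p_j \colon A \to A_j$. Let $T_j$ be the set of tuples of at most $k+2$ points of
$A_j$ with diameter at most $(a+5)R_j$. Define $A'$ as the union of $A$ and all
$V(\sig)$ with $\sig \in T_0 \cup \dots \cup T_l$.

There is $c = c(a,k)$ such that $V(\sig)$ is $(c,0)$-thin at scale $R_j$ for
$\sig \in T_j$. Let $\theta \le s \le 1$. The sets $V(\sig)$ with
$cR_j \le sR/4$ lie within $sR/4$ of $A_l$, and $N(A_l,sR/2) \le (4/s)^a$; if
$s/2 < \theta$, use $|A_l| \le (2/\theta)^a$. The remaining indices satisfy
$2^j \le 4c/s$. They account for polynomially many tuples in terms of $1/s$, each
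with $N(V(\sig),sR) \le (2/s)^c$. So $A'$ is $(b,\theta)$-thin for large $b$.

Let $z$ be a cycle of degree at most $k$ in $P_t(A)$. If $t \ge R$, then
$P_{bt}(A)$ is a simplex. Otherwise choose $i \le l$ with $t \le R_i < 2t$. Then
$z$ is homologous to $p_iz$ in $P_{5t}(A)$. For $1 \le j \le i$, the prism between
$p_{j-1}z$ and $p_jz$ consists of tuples in $T_j$, and $p_0z$ bounds a cone
consisting of tuples in $T_0$. Applying $\phi$, we see that $\phi(p_iz)$ bounds
in $P_r(A')$. Finally, the tuples of $p_iz$ and their faces belong to $T_i$. The
carrier that assigns to $\sig$ the simplex spanned by the sets $V(\tau)$, for
$\tau$ a face of $\sig$, shows that $p_iz - \phi(p_iz)$ bounds in $P_{bt}(A')$
for large $b$. As $t \ge 1$, we may also assume that $bt \ge r$.
\end{proof}


\section{Cores} \label{Sect:cores}

In this section and the next we assume that $n := \conedim(\Gam) < \infty$.

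The sets $A'$ of Proposition~\ref{Prop:hull} depend on choices and do not vary
continuously with $A$. To obtain a canonical substitute we make the choices at
random and keep only what independent choices have in common. The next lemma
shows that enough is left. It is related to the topological Radon
theorem~\cite{BajB}, and the use we make of it was suggested by Gromov's overlap
theorem~\cite{Gro}. The proof is a combinatorial form of Dold's fixed point
transfer~\cite{Dol}.

Let $J$ be an ordered set with $(n+1)(n+2) + 1$ elements, and let $\Sigma$ be the
set of its subsets with at most $n+2$ elements.

\begin{Lem} \label{Lem:block}
Let $Q$ be a simplicial complex and $L$ a full subcomplex. Let
$(Q_\sig)_{\sig \in \Sigma}$ be subcomplexes, increasing with $\sig$, such that
$Q_\es \sub L$. Suppose that:
\begin{enumerate}
\item[\rm (1)] for $\sig \ne \es$, the complex $Q_\sig$ is non-empty, and
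$\bigcup_{\tau \subsetneq \sig} Q_\tau \to Q_\sig$ is zero on homology in degrees
at most $2n+1$;
\item[\rm (2)] the vertices outside $L$ are partitioned into classes such that
every simplex meets at most $n+1$ classes, and no class meets both $Q_\sig$ and
$Q_\tau$ if $\sig \cap \tau = \es$.
\end{enumerate}
Then $L \ne \es$, and $Q_\es \to L$ is zero on homology in degrees at most $n$.
\end{Lem}

\begin{proof}
Let $c_\es$ be a reduced $q$-cycle in $Q_\es$, where $-1 \le q \le n$. By (1) we
find, inductively, chains $c_\sig$ of degree $q + |\sig|$ in $Q_\sig$ such that
\[
\partial c_\tau = \sum_\sig [\tau:\sig]\,c_\sig
\qquad (\es \ne \tau \in \Sigma),
\]
where $[\tau:\sig]$ are the incidence numbers of the augmented simplex on $J$.
We show, from these chains and (2) alone, that $c_\es$ bounds in $L$. For
$q = -1$ and $c_\es = 1$ this says that $L \ne \es$. That case reduces to $q = 0$
by suspending all complexes and chains, so let $q \ge 0$.

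For each class $U$ choose $\sig_U \in \Sigma$ such that $Q_{\sig_U}$ meets $U$,
and put $\sig_U := \es$ if there is none. By (2),
\begin{equation} \label{eq:block}
\sig \cap \sig_U = \es \quad \Longrightarrow \quad Q_\sig \cap U = \es.
\end{equation}
For a simplex $\eta$ of $Q$, let $s(\eta)$ be the least element of $J$ that lies
in no $\sig_U$ with $U \cap \eta \ne \es$. It exists by the choice of $|J|$.

Pass to the barycentric subdivision, and write all chains in terms of flags
$(\eta_0 \supsetneq \eta_1 \supsetneq \dots)$. For $\sig \sub J$ with
$|\sig| = j+1 \ge 1$, define a $j$-cochain $u_\sig$ as follows. Its value on
$(\eta_0,\dots,\eta_j)$ is the sign of the sequence
$(s(\eta_0),\dots,s(\eta_j))$ if this sequence enumerates $\sig$, and zero
otherwise. Then $\delta u_\sig = \sum_\tau [\tau:\sig]\,u_\tau$. Along a flag the
set of classes that are met decreases, so $s$ takes at most $n+2$ values on it.
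Hence $u_\tau = 0$ if $|\tau| = n+3$. For $0 \le j \le n+1$ put
\[
w_j := \sum_{|\sig| = j+1} c_\sig \frown u_\sig, \qquad
z_j := \sum_{|\sig| = j+1} \partial c_\sig \frown u_\sig,
\]
and put $z_{n+2} := 0$. Here
$(\eta_0,\dots,\eta_r) \frown u = u(\eta_0,\dots,\eta_j)\,(\eta_j,\dots,\eta_r)$.
The formula
$\partial(c \frown u) = (-1)^j(\partial c \frown u - c \frown \delta u)$ gives
$\partial w_j = (-1)^j(z_j - z_{j+1})$. Since $\sum_{|\sig| = 1} u_\sig = 1$,
\[
\partial \sum_{j=0}^{n+1} (-1)^j w_j = z_0 = c_\es.
\]
It remains to see that $w_j$ lies in $L$. Let $(\eta_0,\dots,\eta_r)$ occur in
$c_\sig$, with $\sig = \{s(\eta_0),\dots,s(\eta_j)\}$. If $\eta_j$ met a class
$U$, then so would $\eta_0,\dots,\eta_j$, and $\sig$ would be disjoint from
$\sig_U$. This contradicts~\eqref{eq:block}, because $\eta_0$ belongs to
$Q_\sig$. So $\eta_j$ is a simplex of $L$.
\end{proof}

We now fix a scale $R$, to which all thinness conditions refer. Points of $P_R$
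are viewed as probability measures $\mu$ on $X$. An {\em $(a,\theta)$-field}
assigns to each $\mu \in P_R$, equivariantly, a probability measure $\pi_\mu$ on
the finite set of $(a,\theta)$-thin subsets of the $aR$-neighborhood of
$\spt(\mu)$, in such a way that $\mu \mapsto \pi_\mu(A)$ is continuous for each
set $A$. Its {\em core} is
\[
K(\mu) := \bigcap \{ A : \pi_\mu(A) > 0 \}.
\]
Note that $K(\mu') \sub K(\mu)$ for all $\mu'$ close to $\mu$. The basic example
is
\begin{equation} \label{eq:field}
\pi_\mu(\{x\}) := \mu(x).
\end{equation}
This is a $(1,\theta)$-field for every $\theta$. Its core is empty except at the
vertices of $P_R$.

\begin{Prop} \label{Prop:core}
For every $a$ there is $a'$ with the following property. For every
$\theta' \in (0,1]$ there is $\theta \in (0,\theta']$ such that, if
$R \ge 1/\theta$ and $K$ is the core of an $(a,\theta)$-field, then there is an
$(a',\theta')$-field whose core $K'$ satisfies, for all $\mu \in P_R$:
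\begin{enumerate}
\item[\rm (1)] $K(\mu) \sub K'(\mu)$ and $K'(\mu) \ne \es$;
\item[\rm (2)] $P_{\theta R}(K(\mu)) \to P_{\theta'R}(K'(\mu))$ is zero on
homology in degrees at most $n$.
\end{enumerate}
\end{Prop}

\begin{proof}
The value of $\theta \le \theta'/32$ will be fixed at the end. The constants $b$,
$a'$ and $a''$ below depend only on $a$ and $X$.

{\em Random hulls.} A {\em sample} of $\mu$ is a pair $\xi = (A,x)$ with
$\pi_\mu(A) > 0$ and $\mu(x) > 0$. The point $x$ serves only to make the action of
$\Gam$ on samples free. To every tuple $(\xi_1,\dots,\xi_l)$ of samples of a
common measure, $1 \le l \le n+2$, we assign a set $H(\xi_1,\dots,\xi_l)$ that
depends only on the tuple. It is obtained from Proposition~\ref{Prop:hull} with
$k = 2n+1$. For $l = 1$ we apply the proposition to the set $A$ of $\xi_1$, and
for $l > 1$ to the union of the sets $H$ of the subtuples of length $l-1$. By
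freeness, the choices can be made equivariantly. There is a constant $b$ that
serves in all these applications, and such that for samples of $\mu$ each set $H$
is $(b,\theta)$-thin and lies within $bR$ of $\spt(\mu)$.

{\em The new field.} Given $\mu$, let $\xi_1,\xi_2,\dots$ be independent with law
$\pi_\mu \otimes \mu$. For $z \in X$ and $s > 0$ put
\[
p_s(z) := \sum_{l=1}^{n+2}
{\rm Prob}\bigl[ d(z,H(\xi_1,\dots,\xi_l)) \le sR \bigr],
\qquad c_s := 4^{-|J|}(s/8)^{b+1}.
\]
Let $\mathscr{S}$ be the set of powers of $2$ in $[\theta'/8,1]$, and define
\[
g_\mu(z) := \min_{s \in \mathscr{S}} p_s(z)/c_s .
\]
This is equivariant and continuous in $\mu$, and it vanishes outside the
$(b+1)R$-neighborhood of $\spt(\mu)$. Let $s \in \mathscr{S}$, and let
$Z \sub \{g_\mu > 1/2\}$ have mutual distances greater than $3sR$. At most
$(2/s)^b$ points of $Z$ lie within $sR$ of any one set $H$. Taking expectations,
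\[
|Z|\,c_s/2 \le \sum_{z \in Z} p_s(z) \le (n+2)(2/s)^b.
\]
For every $s' \in [\theta',1]$ there is $s \in \mathscr{S}$ with
$s'/8 < s \le s'/4$. Hence, for a suitable $a' \ge b+1$, all non-empty subsets of
$\{g_\mu > 1/2\}$ are $(a',\theta')$-thin.

Let $\pi'_\mu$ be the law of the set $\{g_\mu > \lambda\}$, where $\lambda$ is
uniformly distributed in $(1/2,1)$. It depends continuously on $\mu$, and its core
is $K'(\mu) = \{g_\mu \ge 1\}$. On $K(\mu)$ we have $p_s = n+2$, so
$K(\mu) \sub K'(\mu)$. It remains to prove (2) and that $K'(\mu) \ne \es$; the
latter also shows that $\pi'$ is a field.

{\em A good sample.} Fix $\mu$, and draw independent samples $\xi_i$, $i \in J$.
For $\es \ne \sig \in \Sigma$ put $H_\sig := H((\xi_i)_{i \in \sig})$. For
$s \in \mathscr{S}$ choose an $(sR/4)$-net $Z_{\sig,s}$ of $H_\sig$, depending only
on $H_\sig$ and $s$. It has at most $(8/s)^b$ points. If $\sig,\tau$ are non-empty
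and disjoint, then $H_\tau$ is independent of $Z_{\sig,s}$. So the event
\begin{equation} \label{eq:bad}
\text{some $v \in Z_{\sig,s}$ satisfies $p_{s/2}(v) < c_s$ and
$d(v,H_\tau) \le sR/2$}
\end{equation}
has probability at most $(8/s)^bc_s = 4^{-|J|}s/8$. The sum over all $\sig,\tau,s$
is at most $1/4$. We fix samples for which none of these events occurs.

The union $W$ of the sets $H_\sig$ is $(a'',\theta)$-thin for some $a''$. Put
\[
\delta := \delta(a'',\theta'/32), \qquad \theta := \delta/b^{n+2},
\]
and partition $W$ as in Lemma~\ref{Lem:compact}(2). The classes have diameter at
most $sR/4$ for all $s \in \mathscr{S}$. Suppose that a class $U$ meets both
$H_\sig$ and $H_\tau$, where $\sig \cap \tau = \es$. For each $s \in \mathscr{S}$
there is $v \in Z_{\sig,s}$ with $U \sub B(v,sR/2)$. As~\eqref{eq:bad} fails,
$p_s(z) \ge p_{s/2}(v) \ge c_s$ for all $z \in U$. Thus $U \sub K'(\mu)$.

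Consequently Lemma~\ref{Lem:block} applies to
\[
Q := P_{\delta R}(W), \qquad L := P_{\delta R}(W \cap K'(\mu)), \qquad
Q_\sig := P_{b^{|\sig|}\theta R}(H_\sig),
\]
where $H_\es := K(\mu)$. Since $\delta \le \theta'$, this completes the proof.
\end{proof}


\section{Descent} \label{Sect:descent}

A {\em family} is a locally compact metrizable $\Gam$-space $E$ with a proper,
surjective, equivariant map to $P_R$. Its fibers are denoted $E_\mu$. Maps of
families are continuous, equivariant, and preserve fibers. If the core $K$ of a
field is nowhere empty and $t > 0$, then
\[
E(K,t) := \{ (\mu,\nu) \in P_R \times P_{tR} : \spt(\nu) \sub K(\mu) \}
\]
is a family with fibers $P_{tR}(K(\mu))$. Indeed, it is closed and locally bounded
over $P_R$, because $K(\mu') \sub K(\mu)$ for $\mu'$ near $\mu$.

The dimension of these fibers is not bounded in terms of $a$ and $t$. Passing to a
net would bound it, but nets cannot be chosen continuously. We use a spectral
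truncation instead.

\begin{Lem} \label{Lem:rank}
For every $a$ there is an integer $m$, independent of $R$, with the following
property. If the core $K$ of an $(a,1/24)$-field is nowhere empty, then there are a
family $E'$ whose fibers embed in $\R^m$, a map of families $E(K,1/24) \to E'$, and
a continuous equivariant map $E' \to P_{R/2}$.
\end{Lem}

\begin{proof}
Put $r := R/24$, $c := 48^{-a}$ and $\eta := c^{3/2}/3$. For an $(a,1/24)$-thin set
$A$, let $\varrho_A$ be the average, over all $r$-nets of $A$, of the uniform
probability measure on the net. Put
$\varrho = \varrho_\mu := \sum_A \pi_\mu(A)\varrho_A$. Then
$\varrho(B(x,r)) \ge c$ for all $x \in K(\mu)$.

Let $T_\mu$ be the self-adjoint operator on $l_2(X)$ whose $(y,z)$-entry is
$\sqrt{\varrho(y)\varrho(z)}$ if $d(y,z) \le 3r$, and zero otherwise. Its
Hilbert--Schmidt norm is at most $1$. Put $T'_\mu := h(T_\mu)$, where
$h(\lambda) := {\rm sign}(\lambda)\max\{0,|\lambda| - \eta\}$. Then $T'_\mu$ has
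rank at most $m := \lceil \eta^{-2} \rceil$, satisfies
$\|T_\mu - T'_\mu\| \le \eta$, and depends continuously and equivariantly on $\mu$.
For $(\mu,\nu) \in E(K,1/24)$ put
\[
u := \sum_x \nu(x) \sqrt{\varrho}\;1_{B(x,r)}, \qquad v := T'_\mu u.
\]
Let $E' \sub P_R \times l_2(X)$ be the image of the map $(\mu,\nu) \mapsto (\mu,v)$.
It is a family, and $E'_\mu$ lies in the range of $T'_\mu$.

We have $\|u\| \le 1$, hence $\|v - T_\mu u\| \le \eta$, and
\[
(T_\mu u)(y) = \sqrt{\varrho(y)}\, \sum_x \nu(x)\,
\varrho\bigl(B(x,r) \cap B(y,3r)\bigr).
\]
Fix $x_0 \in \spt(\nu)$. Then $T_\mu u \ge c\sqrt{\varrho}$ on $B(x_0,r)$, and
$T_\mu u = 0$ outside $B(x_0,5r)$. So the function
\[
w_v(z) := \max\bigl\{ 0,\,\|v \cdot 1_{B(z,r)}\| - \eta \bigr\}
\]
satisfies $w_v(x_0) \ge \eta$ and vanishes outside $B(x_0,6r)$. Its normalization is
a point of $P_{12r} = P_{R/2}$ that depends only on $v$. This defines the required
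map on $E'$.
\end{proof}

Fix a contractible, locally finite, free $\Gam$-complex $\mathcal{E}$. For a locally
compact $\Gam$-space $Z$ put $Z_\Gam := (\mathcal{E} \times Z)/\Gam$. A
$\Gam$-module $M$ defines a locally constant sheaf on $\mathcal{E}/\Gam$, and by
pull-back on $Z_\Gam$. We say that $\alpha \in H^k(\Gam;M)$ {\em vanishes on $Z$} if
its pull-back to the sheaf cohomology group $H^k(Z_\Gam;M)$ is zero. It then
vanishes on every space that maps equivariantly to $Z$.

The next lemma is a variant of the Vietoris--Begle theorem, proved by the
truncation argument known as the ghost lemma~\cite{Kel}. For the sheaf theory
see~\cite{Ive}. Neither $k$ nor the dimension of $P_R$ plays a role.

\begin{Lem} \label{Lem:ghost}
Let $E_0 \to E_1 \to \dots \to E_{m+1}$ be maps of families, and suppose that the
fibers of $E_{m+1}$ embed in $\R^m$. Suppose further that
\[
\tilde H^q((E_{q+1})_\mu;M) \to \tilde H^q((E_q)_\mu;M)
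\]
is zero for all $\mu$ and $0 \le q \le m$. If $\alpha \in H^k(\Gam;M)$ vanishes on
$E_{m+1}$, then it vanishes on $P_R$.
\end{Lem}

\begin{proof}
Put $\mathcal{B} := (P_R)_\Gam$, and let $p_q \colon (E_q)_\Gam \to \mathcal{B}$ be
the projection, which is proper. Let $\mathscr{C}_q$ be the mapping cone of
$M \to Rp_{q*}M$, formed with Godement resolutions, so that there are compatible
maps $\mathscr{C}_{q+1} \to \mathscr{C}_q$. By proper base change, the stalks of the
cohomology sheaf $\mathscr{H}^j(\mathscr{C}_q)$ are the groups
$\tilde H^j((E_q)_\mu;M)$. They vanish for $j < 0$, as the fibers are non-empty, and
for $j > m$ if $q = m+1$. There are natural exact sequences
\[
H^{k-1}(\mathcal{B};\mathscr{C}_q) \to H^k(\mathcal{B};M) \to H^k((E_q)_\Gam;M).
\]
So the pull-back of $\alpha$ to $\mathcal{B}$ is the image of some
$\gamma_{m+1} \in H^{k-1}(\mathcal{B};\mathscr{C}_{m+1})$, and hence of its images
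$\gamma_q \in H^{k-1}(\mathcal{B};\mathscr{C}_q)$.

We claim that $\gamma_q$ lifts to the truncation $\tau_{\le q-1}\mathscr{C}_q$. This
holds for $q = m+1$. Suppose that $\gamma_{q+1}$ lifts to
$\tau_{\le q}\mathscr{C}_{q+1}$. The composition
\[
\tau_{\le q}\mathscr{C}_{q+1} \to \tau_{\le q}\mathscr{C}_q
\to \mathscr{H}^q(\mathscr{C}_q)[-q]
\]
factors through the map of sheaves
$\mathscr{H}^q(\mathscr{C}_{q+1}) \to \mathscr{H}^q(\mathscr{C}_q)$, which is zero by
assumption. The exact sequence of the truncation triangle now gives the claim for
$\gamma_q$. Since $\tau_{\le -1}\mathscr{C}_0$ is acyclic, $\gamma_0 = 0$.
\end{proof}

\begin{Prop} \label{Prop:descent}
There is $R_0$ such that, for all $R \ge R_0$, all $\Gam$-modules $M$ and all $k$,
every class in $H^k(\Gam;M)$ that vanishes on $P_{R/2}$ vanishes on $P_R$.
\end{Prop}

\begin{proof}
We choose the constants in the following order. Put $l := 2n+3$ and $a_0 := 1$, and
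let $a_{i+1}$ be the constant $a'$ of Proposition~\ref{Prop:core} for $a = a_i$. Let
$m \ge n+1$ be as in Lemma~\ref{Lem:rank} for $a_l$. Put
\[
t_{m+1} := 1/24, \qquad t_q := \delta(a_l,t_{q+1}/3) \quad (q = m,\dots,n+1).
\]
Put $\theta_l := t_{n+1}$. For $i = l-1,\dots,0$, let $\theta_i$ be the constant
$\theta$ of Proposition~\ref{Prop:core} for $a = a_i$ and $\theta' = \theta_{i+1}$.
Finally put $R_0 := 1/\theta_0$.

Let $R \ge R_0$. Starting from~\eqref{eq:field}, Proposition~\ref{Prop:core} yields
$(a_i,\theta_i)$-fields with nowhere empty cores $K_1 \sub \dots \sub K_l$. Define
\[
E_q := \begin{cases}
E(K_{2q+1},\theta_{2q+1}) & \text{for $0 \le q \le n+1$,} \\
E(K_l,t_q) & \text{for $n+1 \le q \le m$;}
\end{cases}
\]
the two definitions agree for $q = n+1$. Let $E_{m+1}$ be the family $E'$ of
Lemma~\ref{Lem:rank} for $K_l$. It receives a map from
$E_m \sub E(K_l,t_{m+1})$.

We check the hypothesis of Lemma~\ref{Lem:ghost}. For $q \le n$, the inclusion of
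fibers is a composition of two maps that are zero on integral homology in degrees at
most $n$. By the universal coefficient theorem, it is zero on
$\tilde H^q(\cdot\,;M)$. For $q > n$, partition $K_l(\mu)$ by
Lemma~\ref{Lem:compact}(2) into classes of diameter at most $t_{q+1}R/3$, and send
each class to one of its points. This defines a simplicial map
$P_{t_qR}(K_l(\mu)) \to P_{t_{q+1}R}(K_l(\mu))$ that is contiguous to the inclusion
and has image in the $n$-skeleton. So the inclusion is zero on
$\tilde H^q(\cdot\,;M)$.

A class that vanishes on $P_{R/2}$ vanishes on $E_{m+1}$ by Lemma~\ref{Lem:rank},
and hence on $P_R$ by Lemma~\ref{Lem:ghost}.
\end{proof}


\section{Intervals} \label{Sect:intervals}

In this section $X = (\Gam,d)$ is any finitely generated group with $\beta$-stable
intervals, $\beta \ge 1$. Put $e(x,z,y) := d(x,z) + d(z,y) - d(x,y)$ and
$C(x,b) := \{y : b \in I(x,y)\}$. We need two facts
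from~\cite[Lemmas~5.8 and~5.11]{Lan}, the first of which goes back to Cannon.
\begin{enumerate}
\item[(i)] There is a number $N_0$ such that, for each $b \in X$, there are at most
$N_0$ distinct sets $C(x,b)$.
\item[(ii)] For all $x,y,z \in X$, some point of $I(x,y)$ lies within
$\beta\,e(x,z,y)$ of $z$.
\end{enumerate}

\begin{Prop} \label{Prop:disc}
No asymptotic cone of $X$ contains an isometric copy of an open Euclidean disc.
\end{Prop}

\begin{proof}
Say that a pair $(u,b)$ in $X$ has {\em depth $j$} if there are points
$x_0,\dots,x_j = u,b$, lying in this order on a geodesic, and points
$y_1,\dots,y_j$, such that
\[
b \in I(x_k,y_k) \quad \text{and} \quad x_k \notin I(x_{k-1},y_k)
\qquad (1 \le k \le j).
\]
Then $C(x_{k-1},b) \sub C(x_k,b)$, and $y_k$ belongs to the second set only. So
$j < N_0$ by (i). The conditions persist if $b$ is replaced by a point of $I(u,b)$.

Suppose that a cone $Y$ contains an open Euclidean disc. Say that a non-degenerate
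segment in the disc has depth $j$ if its pair of endpoints is a limit of pairs of
depth $j$. Every segment has depth $0$. We obtain a contradiction by showing that a
segment of depth $j$ contains one of depth $j+1$.

After rescaling, the endpoints are $u = (0,0)$ and $b = (1,0)$. They are limits of
pairs $(u_i,b_i)$ of depth $j$. All statements about $i$ hold for almost all $i$. Put
$\lambda := 1/(12\beta + 6)$ and $v := (\frac12 - \lambda,0)$. For
$0 < h \le \lambda$, the point $\bar w := (\frac12,h)$ satisfies
\[
e(u,\bar w,b) \le 2h^2, \qquad
e(u,v,\bar w) \ge \frac{h^2}{3\lambda} - h^2 = (4\beta + 1)h^2.
\]
By (ii) there are $v_i,w_i \in I(u_i,b_i)$ such that $v_i \to v$ and $w_i \to w$,
where $d(w,\bar w) \le 2\beta h^2$. Then $e(u,v,w) \ge h^2$, so
$v_i \notin I(u_i,w_i)$.

Let $\eps = 1/(2l)$ for a large integer $l$. We construct a geodesic from $w_i$ to
$b_i$ that stays near the segment. Put $w_i^0 := w_i$ and $w_i^l := b_i$. For
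$0 < k < l$, use (ii) to choose $w_i^k \in I(w_i^{k-1},b_i)$ so that the distances
$r_k$ from $\lim w_i^k$ to $(\frac12 + k\eps,0)$ satisfy $r_k \le 2\beta r_{k-1}$. If
$h$ is small enough, then all $r_k \le \eps$. A geodesic through these points has its
limit within $4\eps$ of $[\frac12,1] \times \{0\}$.

Let $c_i$ be the first vertex of this geodesic with $v_i \in I(u_i,c_i)$, and let
$y_i$ be the preceding vertex. Then $u_i,v_i,c_i,b_i$ lie in this order on a
geodesic. The integer valued function $f_i := d(\cdot,y_i) - d(\cdot,c_i)$ does not
decrease along geodesics towards $c_i$. Moreover
\[
f_i(u_i) = -1, \qquad f_i(v_i) \ge 0, \qquad f_i(c_i) = 1,
\]
where the inequality holds because $v_i \notin I(u_i,y_i)$. By (ii) there are
$m_i \in I(v_i,c_i)$ with limit within $8\beta\eps$ of
$(\frac12 - \frac{\lambda}{2},0)$. One of the pairs $(v_i,m_i)$ and $(m_i,c_i)$, call
it $(u'_i,b'_i)$, satisfies $f_i(u'_i) = f_i(b'_i) > f_i(u_i)$. This means that
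$b'_i \in I(u'_i,y_i)$ and $u'_i \notin I(u_i,y_i)$. So $(u'_i,b'_i)$ has depth $j+1$.

The limit of this pair is within $8\beta\eps$ of the endpoints of a subsegment of
length at least $\lambda/2$. The limits of pairs of depth $j+1$ form a closed subset
of $Y \times Y$. Letting $\eps \to 0$, we get a subsegment of depth $j+1$.
\end{proof}


\section{Proofs of the main results} \label{Sect:proofs}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Take $R_0$ from Proposition~\ref{Prop:descent}, and put $k_0 := \dim(P_{R_0})$. Let
$M$ be as in the theorem, $k > k_0$, and $\alpha \in H^k(\Gam;M)$. The group $\Gam$
acts on the barycentric subdivision of $P_{R_0}$ with finite stabilizers, and these
have no higher cohomology with coefficients in $M$. So the spectral sequence of
equivariant cohomology gives $H^k((P_{R_0})_\Gam;M) = 0$. By
Proposition~\ref{Prop:descent}, $\alpha$ vanishes on $P_{2^jR_0}$ for all $j$, and
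thus on $P_r$ for all $r < \infty$.

In non-negative degrees, $C_*(P_r)$ is a complex of free $\Z\Gam$-modules that
computes $H^*((P_r)_\Gam;M)$, and $C_*(P_\infty)$ is the bar resolution. Choose $r$
and $\phi$ as in Proposition~\ref{Prop:fill}. The composition of $\phi$ with the
inclusion into $C_*(P_\infty)$ is equivariantly homotopic to the identity up to
degree $k$. Hence $\alpha = 0$.

Taking for $M$ any $\Q\Gam$-module, we get (1). A module coinduced from a
torsion-free subgroup has no higher cohomology over finite subgroups, so (2) follows
from Shapiro's lemma. Finally, $\Gam$ is of type $F_\infty$ by~\cite{Ril}.
Kropholler~\cite[Section~5]{Kro} proved that the finite subgroups of a group of type
$FP_\infty$ with finite rational cohomological dimension have bounded order. This
gives (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:converse}]
Take coefficients in $\Bbbk = \Z$ or $\Q$, and let $k > \cd_\Bbbk(\Gam)$. We show
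that $\check H^k(K,L;\Bbbk) = 0$ for every compact pair $(K,L)$ in an asymptotic
cone. For $\Bbbk = \Q$ this excludes $k$-dimensional balls. For $\Bbbk = \Z$ it gives
the first inequality, since by Alexandroff's theorem the dimension of a finite
dimensional compactum equals its integral cohomological dimension.

Comparing the bar resolution with a projective resolution of length less than $k$, we
get an equivariant, augmentation preserving chain map $\psi$ of $C_*(P_\infty)$ that
is zero in degree $k$. Take $\phi$ and $r$ from Proposition~\ref{Prop:fill}. As
$P_r$ is cocompact, there is $c$ such that $\psi\phi(\sig)$ lies within $cD(\sig)$ of
$\sig$, in all degrees up to $k$. The acyclic carrier theorem gives a homotopy $h$
with the same property, such that $\partial h + h\partial$ is the identity in degree
$k$.

Use the Alexander--Spanier description of \v{C}ech cohomology, and its continuity. A
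given class is represented, for some $\eps > 0$, by a cocycle $f$ on $P_\eps(K)$ that
vanishes on tuples within distance $\eps$ of $L$. Let $\eta > 0$ be small. Choose a
finite set $Z \sub K$ and a map $p \colon K \to Z$ that moves points by at most
$\eta$ and satisfies $p(L) \sub L$. Choose $R \ge 1/\eta$ and an injection
$\iota \colon Z \to (X,d/R)$ that changes distances by at most $\eta$. Let
$\pi \colon X \to Z$ be a nearest point map to $\iota(Z)$, followed by $\iota^{-1}$.
Then $\pi h \iota p$ sends each tuple of $P_\eta(K)$ to a chain within $c'\eta$ of
that tuple, where $c'$ depends only on $c$. So for small $\eta$ the cochain
$f \circ \pi h \iota p$ is defined on $P_\eta(K)$, vanishes on $P_\eta(L)$, and has
coboundary $f \circ p$. Since $f \circ p$ represents the same class as $f$, this class
is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:comb}]
Clearly (2) implies (3). Suppose that $\asrk(\Gam) = \infty$. By Dvoretzky's
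theorem~\cite{Dvo}, every finite subset of $l_2$ then embeds in $(X,d/R)$ with
arbitrarily small error, for some arbitrarily large $R$. Applying this to an
increasing sequence of finite sets with dense union, we get a cone that contains
$l_2$. So (2) and (3) are equivalent.

Let $Y$ be an asymptotic cone with base point $o$. In the limit, \eqref{eq:comb}
yields a map $\gamma \colon Y \times [0,\infty) \to Y$, $C$-Lipschitz in each
variable, with $\gamma(x,0) = o$ and $\gamma(x,t) = x$ for $t \ge C\,d(o,x)$. So $Y$ is
contractible, and (1) implies (2) by Proposition~\ref{Prop:converse}. As $Y$ is
homogeneous, it also follows that every $L$-Lipschitz map from the boundary of a
standard $j$-simplex to $Y$ has a $C_jL$-Lipschitz extension to the simplex.

By Theorem~\ref{Thm:main} it remains to show that $\conedim(\Gam) \le \asrk(\Gam)$;
compare~\cite{Kle} for CAT(0) spaces. Suppose that $K \sub Y$ is compact, of finite
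dimension $k > \asrk(\Gam)$. Take a finite open cover of $K$ of mesh at most $\eps$
and multiplicity at most $k+1$, and a canonical map $\kappa$ from $K$ to its nerve
$Q$. Send each vertex of $Q$ to a point of the corresponding set, and extend over
the skeleta. This gives $g \colon Q \to Y$, Lipschitz on each simplex, such that
$g \circ \kappa$ moves points by at most $c\eps$, where $c$ is independent of $\eps$.

By Kirchheim's results~\cite{Kir}, a Lipschitz map on a $k$-simplex whose image has
positive $k$-dimensional Hausdorff measure is bi-Lipschitz on a compact set of
positive measure. As $k > \asrk(\Gam)$, the set $g(Q)$ therefore has $k$-dimensional
measure zero, and so $\dim(g(Q)) \le k-1$. Thus $K$ admits maps with arbitrarily small
fibers to compacta of dimension at most $k-1$. This forces $\dim(K) \le k-1$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:stable}]
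By Proposition~\ref{Prop:disc}, a combable group with $\beta$-stable intervals
satisfies condition (3) of Theorem~\ref{Thm:comb}. The second statement is proved by
the following example.
\end{proof}

\begin{Expl}
Let $F$ be the free group on $a,b$, and put $T := \{1,a^{\pm1},b^{\pm1}\}$. Give
$G := F \times F \times \Z/2$ the generating set
\[
(T \times T \times \Z/2) \setminus \{ (s,s,1) : s \in T,\ s \ne 1 \},
\]
from which the identity may be discarded. The word length is
\[
|(g,h,\epsilon)| = \begin{cases}
|g| + 1 & \text{if $g = h$ and $\epsilon = 1$,} \\
\max\{|g|,|h|\} & \text{otherwise.}
\end{cases}
\]
Indeed, let $d_0$ be the maximum metric on $F \times F$. If $g \ne h$, every
$d_0$-geodesic from the identity to $(g,h)$ has a step $(s,t)$ with $s \ne t$, and
this step can carry $\epsilon$. If $g = h$, the only $d_0$-geodesic has no such step,
and for $\epsilon = 1$ the generator $(1,1,1)$ must be added. The same argument shows
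that, for $x,y \in G$, every $d_0$-geodesic between their projections is the
projection of a geodesic from $x$ to $y$.

The intervals of $G$ are $4$-stable. To see this, let $v \in I(x,y)$ and
$d(y,y') = 1$, and use the same letters for the projections to $F \times F$. Since
$d_0 \le d \le d_0 + 1$,
\[
d_0(x,v) + d_0(v,y') \le d_0(x,y') + 3.
\]
Choose non-negative integers $r \le d_0(x,v)$ and $r' \le d_0(v,y')$ with
$r + r' = d_0(x,y')$. The $d_0$-balls $B(x,r)$, $B(y',r')$ and $B(v,3)$ intersect
pairwise. They are products of subtrees, so they have a common point. This point
lifts to a point of $I(x,y')$ within distance $4$ of $v$.

Now let $\Gam := G \times \Z$, with the sum of the word metrics. Intervals in $\Gam$
are products, so they are $4$-stable as well. The group is combable, being
quasi-isometric to a product of three trees. Fix $k \ge 1$, and let $Z \sub \Gam$
consist of the points
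\[
x_g := (g^{-1},1,0,0), \qquad y_g := (1,g,1,k) \qquad (g \in F,\ |g| = k).
\]
Then $d(x_g,y_g) = 2k+1$, and all other distances in $Z$ are at most $2k$. Recall that
$\E{Z}$ is the set of minimal functions $f$ with $f(x) + f(y) \ge d(x,y)$ for all
$x,y \in Z$. For any numbers $t_g \in [0,1]$, the function
\[
f(x_g) := k + t_g, \qquad f(y_g) := k + 1 - t_g
\]
is of this kind. So $\E{Z}$ contains a cube of dimension $4 \cdot 3^{k-1}$.
By~\cite[Proposition~3.5]{Lan}, $\E{Z}$ embeds isometrically in $\E{\Gam}$. Hence
$\E{\Gam}$ is infinite dimensional.
\end{Expl}


\end{document}
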